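\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\boldsymbol{E}}
\newcommand{\Pb}{\boldsymbol{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\vol}{\operatorname{vol}}

\title{The Number of Pareto Optima\\ in Random Multiobjective 0--1 Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the number $N_n$ of Pareto optimal points among the $2^n$ subset sums of $n$ independent vectors, uniformly distributed on a convex body $K\subset\R^{d+1}$. If the origin is an interior point of $K$, we prove that $\E N_n\sim c(K)\,n^{2d}/(\ln n)^d$ with an explicit constant. The lower bound holds for every $K$, and covers the random knapsack problem with $d$ profits.

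It follows that the smoothed number of Pareto optima, with $d$ objectives perturbed by densities bounded by $\phi$, can be as large as $c\,(\phi n^2/\ln n)^d$. Hence the exponent $2d$ in the upper bounds of Moitra \& O'Donnell (2012) and Brunsch \& R\"oglin (2015) is optimal. For $d\ge2$ the best earlier lower bounds known to us have exponent at most $d$.

One step of the proof resembles the treatment of order statistics near a trimming threshold by Gribkova \& Helmers (2011).
\end{abstract}

\section{Introduction and main results}

Let $Z_1,Z_2,\dots$ be independent random vectors, uniformly distributed on a convex body $K\subset\R^D$, where $D=d+1\ge2$ is fixed. For $x\in\{0,1\}^n$ put
\begin{equation}
Z(x)=\sum_{i=1}^n x_iZ_i .
\end{equation}
The coordinates of $Z(x)$ are $D$ objectives to be maximized. We say that $x'\ne x$ \emph{dominates} $x$ if $Z(x')\ge Z(x)$ in every coordinate, and that $x$ is \emph{Pareto optimal} if it is not dominated. Let $N_n$ be the number of Pareto optimal $x$. The choice $K=[0,1]^d\times[-1,0]$ gives the random knapsack problem with $d$ profits and one weight.

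The size of the Pareto set governs the running time of enumeration methods such as that of Nemhauser and Ullmann~\cite{nu}. It has mainly been studied in the following \emph{smoothed model}. A set $\mathcal S\subset\{0,1\}^n$ of feasible solutions and one objective are arbitrary. The other $d$ objectives are linear, and their coefficients are independent, with densities on $[-1,1]$ bounded by $\phi$.

For $d=1$ the largest expected number of Pareto optima in this model has order $n^2\phi$ (cf.\ \cite{bv}, \cite{brv}, \cite{bgrr}). For general $d$ a polynomial bound was first obtained by R\"oglin and Teng~\cite{rt}. Moitra and O'Donnell~\cite{mo} reduced it to $O(n^{2d}\phi^{d(d+1)/2})$, and Brunsch and R\"oglin~\cite{br} obtained $O(n^{2d}\phi^d)$ for quasiconcave densities. In the other direction, Brunsch, Goyal, Rademacher and R\"oglin~\cite{bgrr} proved a lower bound of order $n^d$ for independent symmetric coefficients, by way of hyperplane arrangements, and one of order $n^{d-3/2}\phi^d$ for smoothed knapsack instances. To our knowledge, the position of the true exponent between $d$ and $2d$ has remained open for every $d\ge2$.

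We show that the exponent is $2d$. When the origin is interior to $K$ we also find the exact asymptotics of $\E N_n$, which appear to be new even for $d=1$.

One step of our argument resembles the work of Gribkova and Helmers~\cite{gh} on trimmed sums. They isolate the order statistics lying between a population quantile and the sample quantile. By a conditioning argument they show that $j$ such terms contribute a quantity quadratic in $j$, of order $j^2/n$ (Lemmas~4.2 and~5.1 of \cite{gh}). To see the connection, take a unit vector $\theta$ and put $s_i=\theta\cdot Z_i$, $x^\theta_i=\one_{\{s_i>0\}}$. The maximum of $\theta\cdot Z(x)$ is the trimmed sum $\theta\cdot Z(x^\theta)$, and
\begin{equation}\label{deficit}
\theta\cdot\bigl(Z(x^\theta)-Z(x)\bigr)=\sum_{i:\,x_i\ne x_i^\theta}|s_i| .
\end{equation}
Thus the $j$ items nearest to the threshold can be switched in all $2^j$ ways at a cost of order $j^2/n$. After conditioning on the $s_i$, the components of the $Z_i$ orthogonal to $\theta$ are still independent. For $j$ of order $\ln n$ these switches produce Pareto optima with spacing $\ln n/n$, along a surface of area of order $n^d$.

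Several ideas are borrowed. The role of the items near the threshold in knapsack problems goes back to Lueker~\cite{lu} and Dyer and Frieze~\cite{df}. We use maximum entropy measures as Barvinok and Hartigan~\cite{bh} do. Our factorial moment computation is modelled on the proofs of the local random energy model conjecture (\cite{bcmn}, \cite{bk}), and the Fourier argument in Lemma~\ref{cover} on \cite{hr} and \cite{bdm}. The margin used in the upper bound is related to the gap estimates of \cite{brv}, and the copying step in Theorem~\ref{smoothed} follows \cite{bgrr}.

The results are stated in the rest of this section. Section~2 approximates the subset sums locally by a Poisson process, and Section~3 deduces the theorems. The estimates for order statistics near the threshold are collected in Section~4. Two lemmas on conditional distributions are placed in the Appendix.

Let $\Theta$ be the set of unit vectors $\theta$ for which the hyperplane $\theta^\perp$ meets the interior of $K$. For $\theta\in\Theta$ define
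\begin{equation}
g(\theta)=\frac{\vol_d(K\cap\theta^\perp)}{\vol_D(K)},\qquad
Q(\theta)=\frac1{\vol_D(K)}\int_{K\cap\theta^\perp}zz^{\top}dz ,
\end{equation}
where $Q(\theta)$ is regarded as an operator on $\theta^\perp$. With $d\theta$ the surface measure on the sphere, put
\begin{equation}\label{cK}
c(K)=\Bigl(\frac{\pi^2}{3d}\Bigr)^d\int_{\Theta\cap(0,\infty)^D}\theta_1\cdots\theta_D\;g(\theta)^d\det Q(\theta)\,d\theta .
\end{equation}
This constant is finite, and it is positive whenever $\Theta$ meets $(0,\infty)^D$.

\begin{theorem}\label{main}
$(i)$ For every convex body $K$,
\[
\liminf_{n\to\infty}\frac{(\ln n)^d}{n^{2d}}\,\E N_n\ge c(K).
\]
$(ii)$ If the origin is an interior point of $K$, then
\begin{equation}
\E N_n=\bigl(c(K)+o(1)\bigr)\frac{n^{2d}}{(\ln n)^d},\qquad n\to\infty .
\end{equation}
\end{theorem}

\noindent{\bf Example 1.1.} Part $(ii)$ applies to $K=[-1,1]^D$, that is, to independent coefficients uniform on $[-1,1]$. For $d=1$ it gives $\E N_n\sim\pi^2n^2/(36\ln n)$. For the knapsack problem $\Theta$ contains every positive unit vector, so part $(i)$ and \cite{mo} give
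\[
c\,n^{2d}/(\ln n)^d\le \E N_n\le C\,n^{2d}.
\]
With one profit the constant in part $(i)$ is $\pi^2/9$.

\medskip
Our second result concerns the smoothed model.

\begin{theorem}\label{smoothed}
For each $d$ there is $c>0$ such that the following holds for all large $n$ and all $1\le\phi\le2^{n/(5d)}$. There is an instance of the smoothed model in which every random coefficient is uniform on an interval of length $1/\phi$, the remaining objective is linear, and the expected number of Pareto optima is at least
\begin{equation}
c\,\Bigl(\frac{\phi\,n^2}{\ln n}\Bigr)^d .
\end{equation}
\end{theorem}

\noindent{\bf Remark 1.1.} Uniform densities are quasiconcave, so Theorem~\ref{smoothed} shows that the bound $O(n^{2d}\phi^d)$ of \cite{br} is sharp up to the factor $(\ln n)^d$. By Theorem~\ref{main}$(ii)$ this factor is really present for uniform coefficients on $[-1,1]$. We do not decide whether other instances avoid it when $d\ge2$. Nor do we prove equality in part $(i)$ when the origin is not interior to $K$.

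\section{A Poisson approximation}

From now on $n$ is large, and $C,c$ denote positive constants that do not depend on $n$. Put
\begin{equation}
k=\ln n,\qquad \tau=\frac kn,\qquad H_n=d\ln\frac1\tau+\frac D2\ln k ,
\end{equation}
so that $H_n\sim dk$. Let $\one=(1,\dots,1)$ and $\e=\one/\sqrt D$, and let $\pr$ be the orthogonal projection onto $\e^\perp$. Write
\[
\ent(p)=-p\ln p-(1-p)\ln(1-p),\qquad \sigma(u)=\frac1{1+e^{-u}},
\]
\[
b(u)=\ent(\sigma(u))=\ln(1+e^{-|u|})+\frac{|u|}{1+e^{|u|}} .
\]
Then $b'(u)=-u\sigma'(u)$ and $\int_\R b=\pi^2/3$.

Almost surely any $D$ of the $Z_i$ are linearly independent, so for every $\theta$ at most $d$ of the $s_i$ vanish. Hence the equation
\begin{equation}\label{temp}
\sum_{i=1}^n b(s_i/T)=H_n
\end{equation}
has a unique root $T=T(\theta)>0$. Define
\[
u_i=s_i/T,\qquad p_i=\sigma(u_i),\qquad v_i=p_i(1-p_i),\qquad m(\theta)=\sum_{i=1}^np_iZ_i .
\]
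The vector $m(\theta)$ is the trimmed sum $Z(x^\theta)$ with its threshold smoothed over a width $T$. The formula for $b$ gives
\begin{equation}\label{entb}
\sum_i v_i\le\sum_i(1+|u_i|)\,|p_i-x_i^\theta|\le H_n .
\end{equation}

We write $Z_i=s_i\theta+U_i$ with $U_i\in\theta^\perp$. Given $s=(s_1,\dots,s_n)$, the numbers $T,u_i,p_i$ are fixed and the $U_i$ are independent, with means $\bar u(s_i)$ and covariance operators $\Sigma(s_i)$ (Lemma~\ref{cond}). For $\theta\in\Theta$ put
\[
\kappa=3d/\pi^2,\qquad t=\kappa/g(\theta).
\]
We call a sequence of values of $s$ \emph{regular} if
\begin{equation}\label{reg}
\frac T\tau\to t,\qquad \frac1k\sum_iF(u_i)\to\kappa\int_\R F(u)\,du
\end{equation}
for every continuous $F$ with exponential decay. In that case every fixed interval contains a number of the $u_i$ of exact order $k$. Also, since $T\to0$, the terms in \eqref{reg} may be multiplied by $f(s_i)$, for any bounded $f$ continuous at $0$, and the limit is then multiplied by $f(0)$. By Lemma~\ref{lln}, to prove a limit in distribution it suffices to prove it conditionally on regular sequences.

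The points $m(\theta)$ form the boundary of the convex set
\[
\mathcal C_n=\Bigl\{\sum_iq_iZ_i:\ q\in[0,1]^n,\ \sum_i\ent(q_i)\ge H_n\Bigr\}.
\]

\begin{lemma}\label{geom}
The map $m$ is smooth. Let $J_n(\theta)$ be its Jacobian on the unit sphere. Then:

$(i)$ for every Borel function $F\ge0$ on $\e^\perp$,
\[
\int_{\pr\mathcal C_n}F(w)\,dw=\int_{\theta\cdot\e>0}F(\pr m(\theta))\,(\theta\cdot\e)\,J_n(\theta)\,d\theta ;
\]

$(ii)$ every $Z(x)$ lies within distance $Ck$ of $\mathcal C_n$;

$(iii)$ $\sup_\theta\E J_n(\theta)^2\le Cn^{2d}$;

$(iv)$ $J_n(\theta)/n^d\to\det Q(\theta)$ in probability for each $\theta\in\Theta$.
\end{lemma}

\noindent{\bf Proof.} The function $\sum q_is_i+T\sum\ent(q_i)$ is maximal only at $q=p$. So $m(\theta)$ is the unique point of $\mathcal C_n$ with outer normal $\theta$. The definitions make sense for all $\theta\ne0$, and $T$ is smooth by the implicit function theorem. Put $W=\sum v_iZ_iZ_i^\top$. Differentiating $m$ and \eqref{temp} gives $dm=W\,d(\theta/T)$ and $\theta^\top W\,d(\theta/T)=0$. Therefore
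\begin{equation}\label{hess}
\nabla m=\frac1T\Bigl(W-\frac{W\theta\theta^\top W}{\theta^\top W\theta}\Bigr).
\end{equation}
This operator is positive definite on $\theta^\perp$. Hence $m$ is the inverse Gauss map of a smooth strictly convex body, and $\pr\circ\,m$ maps the hemisphere $\theta\cdot\e>0$ bijectively onto the interior of $\pr\mathcal C_n$. Its Jacobian is $(\theta\cdot\e)J_n$, which proves $(i)$.

Take $\lambda=H_n/(n\ln2)$. By concavity of $\ent$, the point $(1-\lambda)Z(x)+\frac\lambda2\sum Z_i$ lies in $\mathcal C_n$. This proves $(ii)$.

By \eqref{entb} and \eqref{hess}, $J_n\le(CH_n/T)^d$. The density of $s_1$ is bounded uniformly in $\theta$, so $\E b(s_1/y)\le Cy$. Since $0\le b\le1$, Chernoff's inequality gives
\[
\Pb(T<y)=\Pb\Bigl(\sum_i b(s_i/y)>H_n\Bigr)\le(Cy/\tau)^{H_n}.
\]
Thus $\E T^{-2d}\le C\tau^{-2d}$, and $(iii)$ follows.

Finally, condition on a regular sequence. By \eqref{reg} and Chebyshev's inequality,
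\[
\frac1k\sum v_iU_iU_i^\top\to\frac{\kappa\,Q(\theta)}{g(\theta)}=tQ(\theta),\qquad
\frac1k\sum v_iu_iU_i\to0
\]
in probability; the second limit uses $\int u\sigma'(u)\,du=0$. Also $\theta^\top W\theta=T^2\sum v_iu_i^2\ge cT^2k$. So on $\theta^\perp$ the bracket in \eqref{hess} is $tkQ(\theta)+o_{\Pb}(k)$. As $T\sim tk/n$, we obtain $(iv)$. $\quad\square$

\medskip
The next lemma describes the subset sums near $m(\theta)$. In it and in Lemma~\ref{local} the constants may depend on $\theta$.

\begin{lemma}\label{poisson}
Let $\theta\in\Theta$ and condition on a regular sequence. Let $\Pi_n$ be the point process formed by
\[
Y(x)=\bigl(Z(x)-m(\theta)\bigr)/T,\qquad x\in\{0,1\}^n .
\]
$(i)$ $\Pi_n$ converges in distribution, in the vague topology, to a Poisson process $\Pi$ on $\R^D$ with intensity $\zeta e^{-\theta\cdot y}dy$, where $0<\zeta=\zeta(\theta)<\infty$.

\noindent$(ii)$ For every $A>0$,
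\[
\lim_{R\to\infty}\limsup_{n\to\infty}\E\,\Pi_n\{y:\ \theta\cdot y\ge R,\ |y|\le A\,\theta\cdot y\}=0 .
\]
\end{lemma}

\noindent{\bf Proof.} We have $Y(x)=S(x)\theta+U(x)/T$, where
\[
S(x)=\sum(x_i-p_i)u_i,\qquad U(x)=\sum(x_i-p_i)U_i .
\]
The number $S(x)$ is not random, and $U(x)$ has mean $M(x)=\sum(x_i-p_i)\bar u(s_i)$. Let $\mu$ be the product measure on $\{0,1\}^n$ with means $p_i$. By \eqref{temp} and \eqref{reg},
\begin{equation}\label{mu}
\mu(x)=e^{S(x)-H_n},\qquad e^{H_n}T^dk^{-d/2}=(t^d+o(1))\sqrt k .
\end{equation}

Fix $r\ge1$ and continuous functions $F_1,\dots,F_r\ge0$ with compact support. For $(i)$ it suffices, by the method of moments, to prove that
\begin{equation}\label{fact}
\sum_{x^1,\dots,x^r\text{ distinct}}\E\prod_{\alpha=1}^rF_\alpha(Y(x^\alpha))\ \longrightarrow\ \prod_{\alpha=1}^r\zeta\int F_\alpha(y)e^{-\theta\cdot y}dy .
\end{equation}
Only tuples with $|S(x^\alpha)|\le C$ for all $\alpha$ contribute.

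Call $(x^1,\dots,x^r)$ \emph{typical} if it has the following two properties.
\begin{itemize}
\item[(a)] Each pattern in $\{0,1\}^r$ equals $(x_i^1,\dots,x_i^r)$ for at least $c_rk$ indices $i$ with $|u_i|\le r^{-1/2}$.
\item[(b)] For all $\alpha,\beta$, the operator $k^{-1}\sum_i(x_i^\alpha-p_i)(x_i^\beta-p_i)\Sigma(s_i)$ is within $\epsilon_n$ of $\delta_{\alpha\beta}\,\kappa\Sigma(0)$.
\end{itemize}
Under $\mu^r$ the sums in (a) and (b) have independent bounded terms and variance $O(k)$. By \eqref{reg} and Bernstein's inequality we can choose $c_r>0$ and $\epsilon_n\to0$ so that
\begin{equation}\label{atyp}
\mu^r(\text{not typical})\le e^{-\sqrt k}.
\end{equation}

\smallskip
\emph{Typical tuples.} These consist of distinct vectors, by (a). Let $\xi=(\xi_1,\dots,\xi_r)\in(\theta^\perp)^r$. The mean of $|\sum_\alpha\pm\frac12\xi_\alpha|^2$ over all choices of signs is $|\xi|^2/4$. The indices in (a) satisfy $|p_i-\frac12|\le1/(4\sqrt r)$. Hence at least $c_rk$ of them satisfy
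\[
\Bigl|\sum_\alpha(x_i^\alpha-p_i)\xi_\alpha\Bigr|\ge|\xi|/4 .
\]
By Lemma~\ref{cond}, the characteristic function of $(U(x^\alpha))_{\alpha\le r}$ is then at most $(1+c|\xi|^2)^{-c_rk/2}$ in modulus.

Let $\gamma$ be the centred normal density on $\theta^\perp$ with covariance $\kappa\Sigma(0)$. By (b), the vectors $(U(x^\alpha)-M(x^\alpha))/\sqrt k$ satisfy the central limit theorem with limit density $\gamma^{\otimes r}$. The bound just obtained allows dominated convergence in the Fourier inversion formula. So the joint density of the $U(x^\alpha)$ is
\begin{equation}\label{lclt}
k^{-rd/2}\Bigl[\prod_\alpha\gamma\Bigl(\frac{z_\alpha-M(x^\alpha)}{\sqrt k}\Bigr)+o(1)\Bigr],
\end{equation}
uniformly in $z$ and in the typical tuple.

Put $G_\alpha(h)=e^{-h}\int_{\theta^\perp}F_\alpha(h\theta+z)\,dz$. By \eqref{mu} and \eqref{lclt}, the typical tuples contribute to \eqref{fact} the amount
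\[
\prod_\alpha\Bigl(t^d\sqrt k\,\E_\mu\bigl[G_\alpha(S)\gamma(M/\sqrt k)\bigr]\Bigr)+o(1).
\]
Here the error terms are controlled by \eqref{atyp} and by the bound $\mu(|S|\le C)=O(k^{-1/2})$ from Lemma~\ref{stone}. By the same lemma this product tends to the right side of \eqref{fact}, with $\zeta=t^d\zeta_0$.

\smallskip
\emph{The remaining tuples.} Let $\rho$ be the largest number of affinely independent vectors in the tuple, and reorder so that these are $x^1,\dots,x^\rho$. Their affine hull contains at most $2^{\rho-1}$ points of $\{0,1\}^n$, so they determine the tuple up to a bounded number of choices.

The $\rho$-tuple $(x^1,\dots,x^\rho)$ is not typical. For $\rho=r$ this is our assumption. For $\rho<r$ write $x^r=\sum_{\alpha\le\rho}\lambda_\alpha x^\alpha$ with $\sum\lambda_\alpha=1$. If all patterns with a single $1$ occurred, each $\lambda_\alpha$ would be $0$ or $1$. Then $x^r$ would equal one of $x^1,\dots,x^\rho$, which is excluded.

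We claim that $(U(x^\alpha))_{\alpha\le\rho}$ has a density bounded by $C$. By \eqref{entb} and $|S(x^\alpha)|\le C$,
\[
\sum_{i:\,x_i^\alpha\ne x_i^\theta}|u_i|=S(x^\theta)-S(x^\alpha)\le H_n+C .
\]
So the $x^\alpha$ differ from each other only at indices with $|s_i|\le CkT=o(1)$. Among these indices there is a set $I$ of size $\rho-1$ on which the rows $x^\alpha-x^1$, $2\le\alpha\le\rho$, have a nonzero integer determinant $\Delta$.

Choose $2^\rho+1$ indices outside $I$, with $|u_i|\le1$, whose values $p_i$ are at least $c$ apart. Two of them, $i$ and $i'$, have the same pattern. The minors of the matrix with rows $x^\alpha-p$ on the columns $(I,i)$ and $(I,i')$ differ by $\pm\Delta(p_i-p_{i'})$. Hence one of these minors is at least $c/2$ in modulus. The corresponding $\rho$ vectors $U_j$ are independent with bounded densities, and conditioning on all the others proves the claim.

The tuple therefore contributes at most $CT^{d\rho}$. By \eqref{mu} and \eqref{atyp}, all remaining tuples together contribute at most
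\[
C\sum_{\rho\le r}(T^de^{H_n})^\rho\,e^{-\sqrt k}\le k^Ce^{-\sqrt k}\to0 .
\]
This proves $(i)$.

\smallskip
For $(ii)$, note that the density of $U(x)$ is at most $Ck^{-d/2}$ if $x$ is typical. It is at most $C$ for every $x$, since $|x_i-p_i|\ge c$ whenever $|u_i|\le1$. For $j\ge1$, the expected number of $x$ with $j\le S(x)<j+1$ and $|U(x)|\le A(j+1)T$ is thus at most
\[
Ce^{H_n-j}(jT)^d\Bigl(k^{-d/2}\mu(j\le S<j+1)+e^{-\sqrt k}\Bigr)\le Cj^de^{-j},
\]
by \eqref{mu} and Lemma~\ref{stone}. Summation over $j\ge R-1$ gives $(ii)$. $\quad\square$

\medskip
For $w\in\e^\perp$ let $\nu(w)$ be the number of Pareto optimal $x$ with $|\pr Z(x)-w|\le\tau$. If $V_d$ is the volume of the unit ball in $\R^d$, then
\begin{equation}\label{count}
N_n=\frac1{V_d\,\tau^d}\int_{\e^\perp}\nu(w)\,dw .
\end{equation}

\begin{lemma}\label{local}
Let $\theta\in\Theta$ have no zero coordinate, and let $\theta\cdot\e>0$. Then $\nu(\pr m(\theta))$ converges in distribution to a random variable $\nu_\theta$. If all $\theta_j>0$, then
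\begin{equation}\label{mean}
\E\nu_\theta=\frac{V_d\,\theta_1\cdots\theta_D}{t^d\,(\theta\cdot\e)} .
\end{equation}
Otherwise $\nu_\theta=0$.
\end{lemma}

\noindent{\bf Proof.} Condition on a regular sequence. We have to count the undominated points of $\Pi_n$ in the cylinder $|\pr y|\le\tau/T$, whose radius tends to $1/t$. Fix $\epsilon>0$.

Suppose that all $\theta_j>0$. With probability at least $1-\epsilon$, for large $n$, the process $\Pi_n$ has a point in a sufficiently large fixed ball. Such a point dominates the part $\e\cdot y<-R$ of the cylinder, for some fixed $R$. The rest of the cylinder, and all points dominating a part of it, lie in an orthant $\{y\ge-C\one\}$. Outside a bounded set this orthant is contained in one of the cones of Lemma~\ref{poisson}$(ii)$.

So, except with probability $2\epsilon$, the count depends only on the restriction of $\Pi_n$ to a fixed ball. The same holds for $\Pi$. Almost surely no two points of $\Pi$ share a coordinate, and none lies on the boundary of the cylinder. Hence the count converges in distribution to the number $\nu_\theta$ of undominated points of $\Pi$ with $|\pr y|\le1/t$.

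Put $\lambda(y)=\zeta e^{-\theta\cdot y}$. The orthant above $y$ has intensity mass $\lambda(y)/(\theta_1\cdots\theta_D)$, so the Mecke formula gives
\[
\E\nu_\theta=\int_{|\pr y|\le1/t}\lambda(y)\exp\Bigl(-\frac{\lambda(y)}{\theta_1\cdots\theta_D}\Bigr)dy .
\]
The integral along each line parallel to $\e$ equals $\theta_1\cdots\theta_D/(\theta\cdot\e)$, whatever the value of $\zeta$. This proves \eqref{mean}.

Now suppose that some $\theta_j<0$. Since $\theta\cdot\e>0$, Lemma~\ref{poisson}$(ii)$ shows that, except with probability $\epsilon$, the cylinder contains no point with $\e\cdot y>R$, for $R$ large. All its other points are dominated by any point of a fixed orthant $\{y>C\one\}$. This orthant has infinite intensity mass, so it contains a point of $\Pi_n$ with probability tending to one. $\quad\square$

\section{Proofs}

\noindent{\bf Proof of Theorem \ref{main}.} By \eqref{count} and Lemma~\ref{geom}$(i)$,
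\[
\frac{\tau^d}{n^d}\,\E N_n\ge\frac1{V_d}\int_{\Theta\cap(0,\infty)^D}\E\Bigl[\nu(\pr m(\theta))\,\frac{J_n(\theta)}{n^d}\Bigr](\theta\cdot\e)\,d\theta .
\]
By Lemmas~\ref{geom}$(iv)$ and~\ref{local} and Fatou's lemma, the lower limit of the right side is at least
\[
\int_{\Theta\cap(0,\infty)^D}t^{-d}\,\theta_1\cdots\theta_D\det Q(\theta)\,d\theta=c(K).
\]
Since $n^d/\tau^d=n^{2d}/(\ln n)^d$, part $(i)$ follows.

For $(ii)$ we need the matching upper bound. Now $\Theta$ is the whole sphere. Choose $a>0$ with $\pm a\one\in K$, fix $0<\epsilon<1$, and put $\eta=\epsilon a/n$. Write $\|x-x'\|$ for the Hamming distance. Call $x$ \emph{robust} if
\[
\max_j\bigl(Z(x)-Z(x')\bigr)_j>\eta\,\|x-x'\|\qquad\text{for all }x'\ne x .
\]
Robust solutions are Pareto optimal. Let $\widetilde N_n$ and $\widetilde\nu(w)$ count them in the same way as $N_n$ and $\nu(w)$.

We first compare $\widetilde N_n$ with $N_n$. For fixed $x$ consider the map
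\[
Z_i\ \longmapsto\ \Bigl(1-\frac\epsilon n\Bigr)Z_i+\frac\epsilon n(2x_i-1)\,a\one,\qquad i=1,\dots,n .
\]
It sends $K^n$ injectively into itself, with Jacobian $(1-\epsilon/n)^{Dn}$. It changes $Z(x)-Z(x')$ into $(1-\epsilon/n)(Z(x)-Z(x'))+\eta\|x-x'\|\one$. So it carries the event that $x$ is Pareto optimal into the event that $x$ is robust. Summing over $x$ we obtain
\begin{equation}\label{rob}
\E\widetilde N_n\ge(1-\epsilon/n)^{Dn}\,\E N_n .
\end{equation}

Next, let $x\ne x'$ be robust. Write $Z(x)-Z(x')=\lambda\e+z$ with $z\perp\e$, and assume without loss of generality that $\lambda\ge0$. Robustness of $x'$ gives $-\lambda/\sqrt D-z_j>\eta\|x-x'\|$ for some $j$. Hence
\begin{equation}\label{sep}
|z|>\eta\,\|x-x'\|,\qquad |\lambda|\le\sqrt D\,|z| .
\end{equation}
In particular the projections of robust points are $\eta$-separated, and
\begin{equation}\label{crude}
\widetilde\nu(w)\le C_\epsilon k^d\qquad\text{for all }w .
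\end{equation}

We now improve \eqref{crude} at $w=\pr m(\theta)$, for a fixed $\theta$ with $\theta\cdot\e>0$. Suppose that the event of Lemma~\ref{cover} occurs, and let $x$ be counted by $\widetilde\nu(w)$. Then $Z(x)=m(\theta)+\lambda\e+z$ with $|z|\le\tau$. We must have $\lambda\ge-Ck\tau$, since otherwise the solution $x^*$ of that lemma would dominate $x$. By \eqref{deficit} and Lemma~\ref{cover} it follows that
\[
\sum_{i:\,x_i\ne x_i^\theta}|s_i|\le Ck\tau .
\]
If $x'$ is another solution counted by $\widetilde\nu(w)$, we therefore have $\sum_{i:\,x_i\ne x_i'}|s_i|\le2Ck\tau$. Also $|Z(x)-Z(x')|\le C\tau$ by \eqref{sep}. On the event of Lemma~\ref{short} this forces $\|x-x'\|>\delta k$. By \eqref{sep} the projections of $Z(x)$ and $Z(x')$ are then more than $\epsilon a\delta\tau$ apart. Consequently there is a constant $L_\epsilon$ such that, uniformly in $\theta$,
\begin{equation}\label{fine}
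\Pb\bigl(\widetilde\nu(\pr m(\theta))>L_\epsilon\bigr)\le2n^{-1/3}.
\end{equation}

Apply \eqref{count} to $\widetilde N_n$. The set $\pr\mathcal C_n$ is convex and has diameter at most $Cn$. By Lemma~\ref{geom}$(ii)$, the set of $w\notin\pr\mathcal C_n$ with $\widetilde\nu(w)>0$ has volume at most $Ckn^{d-1}$. By \eqref{crude} it contributes $o(n^d)$ to the integral. On $\pr\mathcal C_n$ we use Lemma~\ref{geom}$(i)$. The event in \eqref{fine} contributes $O(k^dn^{d-1/6})$ to the expectation, by \eqref{crude}, Lemma~\ref{geom}$(iii)$ and the Cauchy--Schwarz inequality. Thus
\[
\frac{\tau^d}{n^d}\,\E\widetilde N_n\le\frac1{V_d}\int_{\theta\cdot\e>0}\E\Bigl[\min\bigl(\nu(\pr m(\theta)),L_\epsilon\bigr)\frac{J_n(\theta)}{n^d}\Bigr](\theta\cdot\e)\,d\theta+o(1).
\]
By Lemma~\ref{geom}$(iii)$ the variable in square brackets is bounded in $L^2$, uniformly in $n$ and $\theta$. By Lemmas~\ref{geom}$(iv)$ and~\ref{local}, its expectation tends to a limit not exceeding $\E\nu_\theta\,\det Q(\theta)$, for almost every $\theta$. Dominated convergence shows that the upper limit of the right side is at most $c(K)$. By \eqref{rob},
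\[
\limsup_{n\to\infty}\frac{\tau^d}{n^d}\,\E N_n\le e^{D\epsilon}c(K).
\]
It remains to let $\epsilon\to0$. $\quad\square$

\medskip
\noindent{\bf Proof of Theorem \ref{smoothed}.} Put $r=\lfloor n/(4d)\rfloor$ and $n_0=n-2dr\ge n/2$. Apply Theorem~\ref{main} with $K=[-1,1]^D$ to $n_0$ variables $y\in\{0,1\}^{n_0}$. By Fubini's theorem we may fix the last objective, say $f\cdot y$ with $f\in[-1,1]^{n_0}$, so that the expected number of Pareto optima is still at least $c(n^2/\ln n)^d$. Rescaling the other $d$ objectives does not change this number. So we may take their coefficients uniform on $[-\frac1{2\phi},\frac1{2\phi}]$. We call this the base instance.

Divide the other $2dr$ variables into $d$ groups of size $2r$. Their random coefficients are also uniform on intervals of length $1/\phi$. These intervals are centred at $0$, except for the coefficients of objective $j$ in group $j$. Of these, $r$ are centred at $1/2$, and the others at $2^{-2},2^{-3},\dots,2^{-r-1}$.

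Let $\Delta$ be the integer power of $2$ in $[2n/\phi,4n/\phi)$, and put $L=\lfloor r/(2\Delta)\rfloor$. Since $\phi\le2^r$ for large $n$, each number $l\Delta$, $0\le l\le L$, is a multiple of $2^{-r-1}$ in $[0,r/2]$. It is therefore the sum of the centres over some subset of a group; fix one such subset. For $l\in\{0,\dots,L\}^d$ let $z(l)$ select in group $j$ the subset belonging to $l_j$. Let $\mathcal S$ consist of all pairs $(y,z(l))$. As the last objective take
\[
f\cdot y-3n(l_1+\dots+l_d),
\]
which is the restriction to $\mathcal S$ of a linear function.

Objective $j\le d$ at $(y,z(l))$ differs from $l_j\Delta$ by at most $n/(2\phi)\le\Delta/4$. So if $(y',z(l'))$ dominates $(y,z(l))$, then $l_j'\ge l_j$ for every $j$. The last objective then forces $l'=l$, and $y'$ dominates $y$ in the base instance. Each Pareto optimum of the base instance thus gives $(L+1)^d$ Pareto optima. Finally, $L+1>r\phi/(8n)\ge\phi/(40d)$ for large $n$. $\quad\square$

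\section{Some estimates for order statistics near the threshold}

The first two lemmas of this section concern terms near a threshold, as does the quadratic approximation in Lemma~4.2 of \cite{gh}. The first gives the limits of weighted sums of the $s_i$ near the threshold.

\begin{lemma}\label{lln}
Let $\theta\in\Theta$. Every subsequence of the integers has a further subsequence along which $s$ is almost surely regular.
\end{lemma}

\noindent{\bf Proof.} The density of $s_1$ is bounded and continuous at $0$, with value $g=g(\theta)$ there. If $F$ is continuous with exponential decay, then $k^{-1}\sum F(s_i/\tau)$ has mean tending to $g\int F$ and variance $O(1/k)$. Pass to a subsequence along which convergence holds almost surely for the functions $e^{-|u|/j}$, $j\ge1$, and for a countable family that determines vague convergence. Then for every such $F$, and every sequence $y_n\to y>0$,
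\[
\frac1k\sum_iF\Bigl(\frac{s_i}{y_n\tau}\Bigr)\to gy\int F .
\]
For $F=b$ the limit is $gy\pi^2/3$. The left side of \eqref{temp} increases with $T$, and $H_n/k\to d$, so $T/\tau\to t$. Taking $y_n=T/\tau$ and using $gt=\kappa$ we obtain \eqref{reg}. $\quad\square$

\medskip
The second lemma uses the order statistics nearest to the threshold to construct a solution close to $m(\theta)$.

\begin{lemma}\label{cover}
Suppose that the origin is interior to $K$. There is a constant $B$ such that, for large $n$ and every unit vector $\theta$, with probability at least $1-3/n$,
\[
\theta\cdot\bigl(Z(x^\theta)-m(\theta)\bigr)\le Bk\tau,\qquad |Z(x^*)-m(\theta)|\le Bk\tau\quad\text{for some }x^*\in\{0,1\}^n .
\]
\end{lemma}

\noindent{\bf Proof.} All constants below are independent of $\theta$. Let $j_1=\lceil A_1k\rceil$, $j_2=\lceil A_2k\rceil$ and $j=j_1+j_2$. We choose first $A_1$ and then $A_2$ sufficiently large.

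For a suitable $C$, the number of $i$ with $|s_i|\le Cj/n$ is binomial with mean at least $2j$. With probability at least $1-1/n$ it is at least $j$. Condition on such an $s$. The $j$ smallest $|s_i|$ then have sum at most
\begin{equation}\label{quad}
Cj^2/n=O(k\tau).
\end{equation}
Since $jb(1)>H_n$, we also have $T\le Cj/n$. By \eqref{entb},
\[
0\le\theta\cdot\bigl(Z(x^\theta)-m(\theta)\bigr)\le TH_n=O(k\tau),\qquad |Z(x^\theta)-m(\theta)|\le C_1k ,
\]
where $C_1$ does not depend on $A_1,A_2$.

Switching item $i$ in $x^\theta$ changes the component of $Z(x^\theta)$ in $\theta^\perp$ by $U_i'=(1-2x_i^\theta)U_i$. In view of \eqref{deficit} and \eqref{quad}, it suffices to prove the following. With conditional probability at least $1-2/n$, every $z\in\theta^\perp$ with $|z|\le C_1k$ is within $1/n$ of a subset sum of the vectors $U_i'$ of the $j$ nearest items.

By Lemma~\ref{cond} these vectors are independent and bounded in norm by some $C_0$, and their densities are at least $c$ on a fixed ball around $0$. Split them into two groups, of sizes $j_1$ and $j_2$.

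Let $z_1$ be half the sum of the first group. Take a smooth $\psi\ge0$ on $\theta^\perp$, supported in the unit ball, with $\widehat\psi\ge0$ and $\widehat\psi(0)=1$. The average of $n^d\psi(n(\sum_{i\in I}U_i'-z_1-z))$ over all subsets $I$ of the first group equals
\[
(2\pi)^{-d}\int\widehat\psi(\xi/n)\cos(\xi\cdot z)\prod_i\cos(\xi\cdot U_i'/2)\,d\xi .
\]
Let $|z|\le dC_0$ and put $c_0=1/(dC_0)$. On $|\xi|\le c_0$ the integrand is nonnegative, and the part $|\xi|\le c_0/\sqrt{j_1}$ contributes at least $cj_1^{-d/2}$. On $|\xi|>c_0$ we have $\E|\cos(\xi\cdot U_i'/2)|\le q<1$. Hence
\[
\E\int_{|\xi|>c_0}\widehat\psi(\xi/n)\prod_i|\cos(\xi\cdot U_i'/2)|\,d\xi\le Cn^dq^{j_1}\le n^{-2}
\]
if $A_1$ is large. By Markov's inequality, with probability at least $1-1/n$ the average is positive for all $|z|\le dC_0$. Every point within $dC_0$ of $z_1$ is then within $1/n$ of a subset sum of the first group.

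For the second group consider the convex set of all sums $\sum q_iU_i'$ with $0\le q_i\le1$. Its support function at a unit vector $\xi$ is $\sum(\xi\cdot U_i')_+$. This has mean at least $cj_2$ and is $C_0j_2$-Lipschitz in $\xi$. Apply Hoeffding's inequality on a fixed finite net of the sphere. For $A_2$ large, with probability at least $1-1/n$ the set contains the ball of radius $cj_2/2\ge C_1k+C_0j_1$ around $0$. It then contains $z-z_1$ whenever $|z|\le C_1k$.

Every point of this set has a representation with at most $d$ fractional $q_i$, so it is within $dC_0$ of a subset sum. Subtracting that subset sum from $z$ leaves a point within $dC_0$ of $z_1$, to which the result for the first group applies. $\quad\square$

\medskip
The last lemma shows that two nearby solutions differ in many items.

\begin{lemma}\label{short}
For every $B$ there is $\delta>0$ such that, for large $n$ and every unit vector $\theta$, the following holds with probability at least $1-n^{-1/3}$. There are no $x\ne x'$ with
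\[
\|x-x'\|\le\delta k,\qquad \sum_{i:\,x_i\ne x_i'}|s_i|\le Bk\tau,\qquad |Z(x)-Z(x')|\le B\tau .
\]
\end{lemma}

\noindent{\bf Proof.} Fix a set of $j$ indices and $j$ signs. The pairs $(s_i,U_i)$ have a bounded density with bounded support. So the probability that $\sum|s_i|\le Bk\tau$ and $|\sum\pm U_i|\le B\tau$ is at most $\tau^d(Ck\tau)^j/j!$. There are at most $(2n)^j/j!$ choices of the set and the signs, and $nk\tau=k^2$. Hence, for $\delta<1$, the probability of the exceptional event is at most
\[
\tau^d\sum_{j\le\delta k}\frac{(Ck)^{2j}}{(j!)^2}\le\tau^d\delta^{-2\delta k}\sum_{j\ge0}\frac{(C\delta k)^{2j}}{(j!)^2}\le\tau^d\bigl(\delta^{-2\delta}e^{2C\delta}\bigr)^k .
\]
For small $\delta$ this is at most $\tau^dn^{1/2}\le n^{-1/3}$. $\quad\square$

\section{Appendix}

The first lemma describes a conditional distribution, as does \cite[Lemma~5.1]{gh}. For a unit vector $\theta$ and $h\in\R$ put $K_h=\{z\in\theta^\perp:h\theta+z\in K\}$.

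\begin{lemma}\label{cond}
Given $s$, the vectors $U_i$ are independent and uniform on $K_{s_i}$. The density of $s_1$ is bounded uniformly in $\theta$.

If $\theta\in\Theta$, there is $h_0>0$ such that the sets $K_h$, $|h|\le h_0$, contain a common ball. The density of $s_1$, and the mean $\bar u(h)$ and covariance $\Sigma(h)$ of the uniform law on $K_h$, are continuous at $0$, and $\Sigma(0)$ is positive definite. For $|h|\le h_0$ the characteristic function $\chi_h$ of this law satisfies
\[
|\chi_h(\xi)|\le(1+c|\xi|^2)^{-1/2}.
\]
If the origin is interior to $K$, then $h_0$ and the radius of the ball can be chosen independently of $\theta$, with the ball centred at $0$.
\end{lemma}

\noindent{\bf Proof.} The first two statements follow from Fubini's theorem. A ball contained in $K$ and centred at a point of $\theta^\perp$ gives the common ball. Because $\theta^\perp$ meets the interior of $K$, the indicator of $K_h$ tends to that of $K_0$ almost everywhere as $h\to0$. This gives the continuity statements.

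For $|h|\le h_0$, every one-dimensional marginal density of the uniform law on $K_h$ is bounded by $C$, and is unimodal by Brunn's theorem. Integration by parts gives $|\chi_h(\xi)|\le C/|\xi|$. The law is also a mixture that puts a fixed positive weight on the uniform law on the common ball. Hence $|\chi_h(\xi)|\le1-c|\xi|^2$ on any fixed bounded set. Together these two bounds give the one stated. $\quad\square$

\medskip
The second lemma is a local limit theorem. Its notation is that of the proof of Lemma~\ref{poisson}.

\begin{lemma}\label{stone}
For a regular sequence, $\sup_h\mu(h\le S\le h+1)\le C/\sqrt k$. Moreover, there is $\zeta_0=\zeta_0(\theta)>0$ such that
\begin{equation}\label{llt}
\sqrt k\,\E_\mu\bigl[G(S)\gamma(M/\sqrt k)\bigr]\to\zeta_0\int G
\end{equation}
for every continuous $G$ with compact support.
\end{lemma}

\noindent{\bf Proof.} Under $\mu$ the pair $(S,M)$ is a sum of independent centred vectors. By \eqref{reg} and Lyapunov's theorem, $(S,M)/\sqrt k$ converges to a normal vector $(S_\infty,M_\infty)$. The variance of $S_\infty$ is $\sigma_0^2=\kappa\int u^2\sigma'(u)\,du>0$. The two components are independent, because $\int u\sigma'(u)\,du=0$.

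Fix $L\ge1$ and let $|\lambda|\le L$. We use the inequality $1-\cos(\alpha+\beta)\ge\frac12(1-\cos\alpha)-\frac12\beta^2$, the bound $\sum v_i=O(k)$, and the presence of at least $ck$ indices with $1/(2L)\le u_i\le1/L$. These give
\begin{equation}\label{cf}
\begin{split}
\bigl|\E_\mu e^{\mathrm i\lambda S+\mathrm i\xi\cdot M/\sqrt k}\bigr|
&\le\exp\Bigl(-\sum_jv_j\bigl(1-\cos(\lambda u_j+\xi\cdot\bar u(s_j)/\sqrt k)\bigr)\Bigr)\\
&\le\min\bigl(1,e^{-ck\lambda^2+C|\xi|^2}\bigr).
\end{split}
\end{equation}
The case $\xi=0$ and Esseen's concentration inequality give the first assertion.

Now let $G$ be continuous and integrable, with $\widehat G$ supported in $[-L,L]$. Write $G$ and $\gamma$ as Fourier integrals and substitute $\lambda=\lambda'/\sqrt k$. The integral of the bound \eqref{cf} over $\lambda'$ is at most $C(1+|\xi|)$, and $\widehat\gamma$ is Gaussian. Dominated convergence therefore gives \eqref{llt}, with
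\[
\zeta_0=(2\pi\sigma_0^2)^{-1/2}\,\E\gamma(M_\infty).
\]
Finally, the left side of \eqref{llt} is a positive linear functional of $G$. A continuous function with compact support lies between two functions of the class just treated whose integrals are arbitrarily close (cf.\ \cite[Chapter~10]{brei}). So \eqref{llt} extends to all such functions. $\quad\square$

\end{document}
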